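\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\perm}{perm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}

\title{Lifting Branched Covers and Solving Equations in Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Diophantine problem is decidable in every braid group: for each $n$ there is an algorithm which determines whether a finite system of equations over $B_n$ has a solution, with the permutations of the unknowns prescribed if desired. It follows that one can decide, in every dimension, whether an $n$-sheeted covering or smooth branched covering lifts to a codimension two braided embedding. It also follows that quasipositivity of braids and Stein fillability of planar open books are decidable. The proof uses the curve graph to replace a system on $n$ strands by finitely many systems on fewer strands.
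\end{abstract}

\section{Introduction}

Two classical algorithms underlie most computations with braids. Artin \cite{Ar} showed how to decide whether two words represent the same braid, and Garside \cite{Ga} showed how to decide whether two braids are conjugate. Since every link is a closed braid \cite{Al}, these algorithms bring algebra to bear on knot theory.

In higher dimensions a closed braid is described by a homomorphism into the braid group, rather than by a single element. Asking whether a braid with given properties exists then means asking whether a system of equations in many unknowns has a solution. The purpose of this article is to show that every such system can be decided.

\subsection{Braided embeddings}
An embedding $f:M\rightarrow N\times D^2$ is \emph{braided} if its projection $p:M\rightarrow N$ is a branched covering, and we then say that $f$ \emph{lifts} $p$.

\begin{question}\label{Qlift}
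Which branched coverings lift to braided embeddings?
\end{question}

Hansen \cite{Ha} showed that an unbranched covering lifts exactly when its monodromy lifts from the symmetric group to the braid group, and Petersen \cite{Pe} settled the case of abelian fundamental group. Every closed oriented three manifold has some branched covering over $S^3$ which lifts \cite{HLM}, but Carter and Kamada \cite{CK,CK2} and Etnyre and Furukawa \cite{EF} found coverings which do not. Kolay \cite{Ko} determined when a lift extends across the branch locus, and applied this to coverings branched over two-bridge, torus and pretzel knots.

\begin{example}
A covering of the Klein bottle is a pair of permutations with $a^2=b^2$. It lifts when there are braids with these permutations satisfying $\alpha^2=\beta^2$. A simple covering branched over a knot lifts when the Wirtinger relations have a solution in conjugates of $\sigma_1^{\pm1}$ with prescribed permutations. Both problems are solved only in special cases in \cite{Ko}.
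\end{example}

We give an algorithmic answer to Question \ref{Qlift} in all degrees and all dimensions. As in \cite{Ko}, the branch locus of a smooth branched covering is required to be a submanifold with trivial normal bundle.

\begin{thm}\label{thmlift}
For every $n$ there is an algorithm which decides
\begin{enumerate}
\item whether a given $n$-sheeted covering of a compact manifold lifts to a braided embedding;
\item whether a given $n$-sheeted smooth branched covering of a closed manifold lifts to a smooth braided embedding.
\end{enumerate}
When a lift exists, the algorithm finds its braid monodromy.
\end{thm}

The input is a finite presentation of the fundamental group of the complement of the branch locus, the permutations assigned to the generators, and a meridian of each component of the branch locus.

\subsection{Equations in braid groups}
An \emph{equation} over a group is an expression $w=1$, where $w$ is a word in some unknowns, their inverses, and elements of the group, called \emph{coefficients}. The \emph{Diophantine problem} asks for an algorithm which decides whether a finite system of equations has a solution.

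Makanin \cite{Ma} found such an algorithm for free groups. It was extended to hyperbolic groups by Rips and Sela \cite{RS} and Dahmani and Guirardel \cite{DG}, to many relatively hyperbolic groups by Dahmani \cite{Da}, and to right-angled Artin groups by Diekert and Muscholl \cite{DM}. The group $B_3$ is virtually the product of a free group with $\mathbb Z$, and is covered by \cite{CHR}. For $n\geq4$ certain special systems could be decided, such as conjugacy \cite{Ga}, extraction of roots \cite{St} and simultaneous conjugacy \cite{LL}. To our knowledge the general problem was open for every $n\geq4$. It is our main result.

\begin{thm}\label{thmmain}
For every $n$ there is an algorithm which takes a finite system of equations over $B_n$, together with prescribed permutations for any of the unknowns, and decides whether it has a solution.
\end{thm}

We record two more consequences. A braid is \emph{quasipositive} if it is a product of conjugates of $\sigma_1$. These braids arise as boundaries of pieces of algebraic curves \cite{Ru}. Orevkov showed how to recognize them in special cases, including three strands \cite{Or1} and exponent sum two \cite{Or2}.

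\begin{cor}\label{corqp}
For every $n$, it is decidable whether an $n$-braid is quasipositive.
\end{cor}

\begin{cor}\label{corstein}
For every compact planar surface, it is decidable whether an open book with this page and a given monodromy supports a Stein fillable contact structure.
\end{cor}

\subsection{Removing a strand}
The proof is an induction on the number of strands. For the induction to close, we must allow unknowns in several braid groups at once, tied together by cabling. Suppose $y\in B_k$ has a permutation fixing $i$, and $z\in B_l$. We write $y\circ_iz\in B_{k+l-1}$ for the braid obtained by replacing the $i$-th strand of $y$ with $l$ parallel strands carrying the braid $z$.

\begin{defi}
A \emph{system of level $m$} has finitely many unknowns, each assigned to one of the groups $B_2,\dots,B_m$, and finitely many conditions of the following kinds:
\begin{enumerate}
\item an equation, with coefficients, among unknowns in the same group;
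\item a prescription of the permutation of an unknown;
\item a cabling condition $x=y\circ_1z$, which includes the requirement that the permutation of $y$ fix $1$.
\end{enumerate}
\end{defi}

\begin{thm}\label{thmred}
For every $m\geq3$ there is an algorithm which converts a system of level $m$ into finitely many systems of level $m-1$, so that the first has a solution if and only if one of the others does.
\end{thm}

A system of level $2$ consists of linear equations and parity conditions over $B_2\cong\mathbb Z$, and is decidable. Hence Theorem \ref{thmred} implies Theorem \ref{thmmain}.

The proof has two halves, both using the action of $B_m$ on the curve graph. In Section \ref{Sbounded} we treat solutions which move a base curve a bounded distance. An isoperimetric inequality of Webb \cite{We} lets us rewrite their equations inside stabilizers of curves, which are products of smaller braid groups. In Sections \ref{Spaths} and \ref{Sremove} we remove the bound, at the cost of solving equations in a virtually free group.

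The second half follows the plan of Rips and Sela \cite{RS}, and the cylinders and slices below are variants of theirs. Dahmani and Fujiwara \cite{DF} built such cylinders in the curve graph from Bowditch's finiteness theorem \cite{Bo}, and globally stable ones are constructed in \cite{PSZ}. We obtain the stability we need by a short averaging argument, in the spirit of Mineyev \cite{Mi}. The reduction of an infinite alphabet to a finite one resembles that of Diekert and Lohrey \cite{DL}.

\section{Background}

Until Section \ref{Sapp} we fix $m\geq3$. A \emph{constant} is a number depending only on $m$. Our algorithms are allowed to contain finitely many constants and finitely many fixed braids.

\subsection{Stabilizers of curves}
We write $\perm:B_m\rightarrow S_m$ for the permutation and $\exp:B_m\rightarrow\mathbb Z$ for the exponent sum. The group $B_m$ acts on the left on isotopy classes of curves in the disc with $m$ punctures. All our curves enclose at least $2$ and at most $m-1$ punctures. A curve is \emph{round} if it is a circle enclosing consecutive punctures $i,\dots,i+l-1$. Its stabilizer is a direct product, by the isomorphism
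$$\{y\in B_{m-l+1}: \perm(y)\text{ fixes } i\}\times B_l\longrightarrow \text{Stabilizer},\qquad (y,z)\mapsto y\circ_iz$$
(see \cite{GW}). We call $y$ and $z$ the \emph{coordinates} of $y\circ_iz$ at the curve. Both have fewer than $m$ strands.

Let $c_l$ be the round curve enclosing the first $l$ punctures, and let $P_l$ be its stabilizer. Every curve is in the orbit of exactly one $c_l$, and we call $l$ its \emph{type}. If $u$ carries $c_l$ to a round curve, then $u$ is itself a cabled braid. So for $s\in P_l$, the coordinates of $usu^{-1}$ at $uc_l$ are the conjugates of the coordinates of $s$ by two braids depending only on $u$.

\subsection{Periodic braids}
The center of $B_m$ is generated by the full twist $\Delta^2$, which has exponent sum $\nu=m(m-1)$. We split off the center by adjoining a root:
$$\widehat B=(B_m\times\langle\zeta\rangle)/(\Delta^2=\zeta^\nu).$$
Extend $\exp$ by $\exp(\zeta)=1$, and let $G$ be its kernel. Then $\widehat B=G\times\langle\zeta\rangle$ and $G\cong B_m/\langle\Delta^2\rangle$. Define a surjection onto a finite group by
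$$\chi:\widehat B\rightarrow Q=S_m\times\mathbb Z/\nu,\qquad \chi(b\zeta^i)=(\perm(b),i)\quad(b\in B_m).$$
Its kernel is the pure braid group, and $B_m=\chi^{-1}(S_m\times0)$.

\begin{lem}\label{torsion}
The map $\chi$ is injective on every finite subgroup of $\widehat B$. If $H$ is finite and $\alpha,\beta:H\rightarrow\widehat B$ are homomorphisms with $\chi\alpha=\chi\beta$, then $\alpha$ and $\beta$ are conjugate by a pure braid.
\end{lem}

\begin{proof}
The first statement holds because braid groups are torsion free. It shows that $\alpha$ and $\beta$ have the same kernel, so we may assume both are injective. A finite subgroup of $\widehat B$ lies in $G$. Its pre-image in $B_m$ is torsion free and virtually cyclic, hence cyclic. Thus $H$ has a single generator $h$.

Write $\alpha(h)=b\zeta^i$ and $\beta(h)=b'\zeta^i$ with $0\leq i<\nu$. The braids $b$ and $b'$ are periodic, have the same permutation, and have exponent sum $-i$. By the theorem of Ker\'ekj\'art\'o and Eilenberg \cite{CoK}, each is conjugate to a rigid rotation, namely a power of $\sigma_1\cdots\sigma_{m-1}$ or of $\sigma_1^2\sigma_2\cdots\sigma_{m-1}$. These two braids have exponent sums $m-1$ and $m$. A power of one has the exponent sum of a power of the other only when both are the same power of $\Delta^2$. Hence $b'=u^{-1}bu$ for some $u\in B_m$, and $\perm(u)$ commutes with $\perm(b)$.

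Any permutation commuting with the permutation of a rigid rotation is induced by a motion of the punctures which is symmetric under that rotation. So some $v$ commutes with $b$ and has $\perm(v)=\perm(u)$. The pure braid $v^{-1}u$ conjugates $b$ to $b'$.
\end{proof}

\subsection{The curve graph}
Let $X$ be the curve graph of the punctured disc, or equivalently of the sphere with $m+1$ punctures. For $m\geq4$ its edges join disjoint curves. For $m=3$ they join curves which meet twice, and $X$ is the Farey graph. The group $B_m$ acts with finitely many orbits of vertices and edges, and we let $\zeta$ act trivially. We write $U_r(\cdot)$ for closed $r$-neighbourhoods in the vertex set. Put $o=c_2$, and call $d(o,go)$ the \emph{displacement} of $g$.

The graph $X$ is connected and hyperbolic \cite{MM1}. We fix $\delta\geq1$ so that Gromov products satisfy
$$(a|c)_x\geq\min\{(a|b)_x,(b|c)_x\}-\delta.$$
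Two curves at distance at least $3$ fill the surface. So a finite set of vertices of diameter at least $3$ has finite stabilizer in $G$.

For $m\geq4$ we use the \emph{tight} geodesics of Masur and Minsky \cite{MM2}, and for $m=3$ we call every geodesic tight. Any two vertices are joined by a tight geodesic, and tightness is preserved by $G$ and by reversal. We need only one more property.

\begin{thm}[Bowditch {\cite[Theorem 1.2]{Bo}}; see also \cite{BF}]\label{bowditch}
For every $k$ there are $k'$ and $K$ such that the following holds for all $r\geq0$. Let $c$ be a vertex of a tight geodesic from $a$ to $b$, with $d(c,\{a,b\})\geq r+k'$. Then at most $K$ vertices of $U_k(c)$ lie on tight geodesics from $U_r(a)$ to $U_r(b)$.
\end{thm}

The case $m=3$ is not part of Bowditch's statement, but it is elementary. If $d(x,y)\geq2$ in the Farey graph, some edge whose two endpoints are adjacent to $x$ separates $x$ from $y$. A geodesic from $x$ to $y$ must begin by stepping to one of these endpoints, so there are at most $2^{d(x,y)}$ geodesics. Now take $k'=k+5$, and apply this with $y=c$ and with $x$ each of the two vertices of the given geodesic at distance $k+3$ from $c$. We get two edges near $c$, which separate $U_k(c)$ from $U_r(a)$ and from $U_r(b)$. Every vertex to be counted lies on a geodesic from an endpoint of the first edge to an endpoint of the second, and this bounds their number.

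\subsection{Contracting loops}
Given a finite set of closed paths in $X$, called \emph{basic loops}, a \emph{move} on an edge path consists of inserting a $B_m$-translate of a basic loop at one of its vertices, or the reverse operation.

\begin{prop}\label{filling}
There are finitely many basic loops, each based at some $c_l$, and a computable function $A$, such that every closed path of length at most $r$ can be made constant by at most $A(r)$ moves.
\end{prop}

\begin{proof}
For $m\geq5$ the curve complex satisfies a linear combinatorial isoperimetric inequality, by Webb \cite{We}. That is, a closed path of length $r$ bounds a simplicial disc whose number of triangles is at most a constant times $r$. As basic loops we take representatives of the orbits of backtracks and of boundaries of triangles.

For $m=3,4$ the complex has lower dimension, and we argue directly. Suppose a closed path is not an isometrically embedded cycle, where backtracks count as such cycles. Inserting a shortcut and its reverse splits it into two shorter closed paths. By induction on length, it is enough to show that there are finitely many orbits of isometric cycles. Their lengths are bounded, by hyperbolicity. In the Farey graph they are the backtracks and the triangles.

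Let $m=4$, so that the surface is a sphere with five punctures. Here $X$ has no cycles of length $3$ or $4$. Let $(a_j)$ be an isometric cycle of length at least $5$. A proper essential subsurface $F$ is a four-holed sphere bounded by a curve $c$, or an annulus with core $c$. In the first case only $c$ fails to cut $F$, and in the second case only $c$ and its neighbours fail. If $c=a_i$, its neighbours on the cycle are $a_{i\pm1}$. If $c$ is off the cycle, it has at most one neighbour on it, since two would give a cycle of length $3$ or $4$. So the $a_j$ which cut $F$ form a connected part of the cycle. Their subsurface projections to $F$ therefore have bounded diameter \cite[Lemma 2.3]{MM2}.

Let $\mathfrak m_j$ be the marking with base $\{a_j,a_{j+1}\}$ and transversals given by $a_{j+2}$ and $a_{j-1}$. We have shown that the projections of any two of these markings to any subsurface are a bounded distance apart. By the distance formula \cite[Theorem 6.12]{MM2}, the $\mathfrak m_j$ have bounded diameter in the marking graph. That graph is locally finite with finitely many orbits of vertices. Hence there are finitely many orbits of cycles.
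\end{proof}

\subsection{Virtually free groups}
The only decidability result we import is the following extension of Makanin's theorem.

\begin{thm}[Dahmani and Guirardel {\cite[Theorem 3]{DG}}]\label{DGthm}
There is an algorithm which takes a finite presentation of a virtually free group, a finite system of equations over it, and rational constraints on the unknowns, and decides whether there is a solution.
\end{thm}

Prescribing the image of an unknown under a given homomorphism to a finite group is a rational constraint. This is the only kind we use.

\section{Solutions of bounded displacement}\label{Sbounded}

\subsection{Definable sets}
Call a set of tuples of braids \emph{definable} if it is a finite union of projections of solution sets of systems of level $m-1$. Finite unions, finite intersections and projections of definable sets are definable. We identify an element of $P_l$ with its pair of coordinates, so that multiplication in $P_l$ is definable. The relation $x=y\circ_iz$ is definable for every $i$ when $x$ has fewer than $m$ strands, because it differs from the case $i=1$ by conjugation with fixed braids.

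In each orbit of oriented edges of $X$, choose an edge $e$ which starts at some $c_l$. Write its other end as $t_ec_{l'}$, with $t_e\in B_m$. We say that $e$ goes from type $l$ to type $l'$.

\begin{lem}\label{edge}
The set $\{(s,s')\in P_l\times P_{l'}:st_e=t_es'\}$ is definable.
\end{lem}

\begin{proof}
For $m=3$ this set is a subgroup of $P_2\times P_2\cong\mathbb Z^4$, and can be described by linear equations over $B_2$.

For $m\geq4$ the ends of $e$ are disjoint curves, so some $u\in B_m$ carries both of them to round curves $c$ and $c'$. The equation says that $usu^{-1}=(ut_e)s'(ut_e)^{-1}$. Conjugating coordinates by fixed braids is definable. It therefore suffices to define the relation between the coordinates at $c$ and at $c'$ of a braid fixing both curves.

Such a braid is obtained from some braid $y$ by two cablings, with interior braids $z$ and $z'$. If $c'$ lies inside $c$, its coordinates at the two curves are
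$$(y,\ z\circ z')\qquad\text{and}\qquad(y\circ z,\ z').$$
If the curves lie side by side, they are
$$(y\circ z',\ z)\qquad\text{and}\qquad(y\circ z,\ z').$$
Here each $\circ$ carries a fixed index. Every braid in these formulas has fewer than $m$ strands, so the relation is definable.
\end{proof}

\subsection{Words}
A \emph{word} of length $r$ is an expression
$$w=p_0\,t_{e_1}\,p_1\cdots t_{e_r}\,p_r,$$
where $p_i\in P_{l_i}$ and $e_i$ goes from type $l_{i-1}$ to type $l_i$. Its \emph{shape} is the sequence $(l_0,e_1,\dots,e_r)$, and its \emph{value} is the product in $B_m$. Its \emph{path} starts at $c_{l_0}$ and has $i$-th edge $p_0t_{e_1}\cdots p_{i-1}\,e_i$. Given any path starting at some $c_l$, and any braid $g$ carrying some $c_{l'}$ to its endpoint, there is a word with this path and value $g$: choose the $p_i$ one after another. In particular, the braids of displacement at most $R$ are the values of the words of length at most $R$ from type $2$ to type $2$.

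\begin{lem}\label{words}
Fix a shape from type $2$ to type $2$. The set of tuples $(p_0,\dots,p_r)$ for which the word has value $1$ is definable, and a definition can be computed from the shape.
\end{lem}

\begin{proof}
Consider two operations on words, both of which preserve the value.

A \emph{slide} replaces $p_{i-1}\,t_{e_i}\,p_i$ by $(p_{i-1}s)\,t_{e_i}\,(s'^{-1}p_i)$, where $st_{e_i}=t_{e_i}s'$ as in Lemma \ref{edge}. Two words with the same path and the same value differ by one slide at each edge. Indeed $p_0e_1=p_0'e_1$ shows that $p_0^{-1}p_0'$ fixes $e_1$, so a slide makes the first letters agree. We continue from left to right, and the last letters agree because the values do.

For each basic loop, fix a word $w_j$ which has this loop as its path and has value $1$. An \emph{insertion} writes some $p_i$ as a product $p'p''$ in $P_{l_i}$, replaces it by $p'w_jp''$, and multiplies out adjacent letters. This inserts a translate of the basic loop in the path. Every translate based at the $i$-th vertex is obtained from some choice of $p'$.

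Between words of given shapes, both operations are definable relations. Now suppose $w$ has value $1$, so that its path is closed. Proposition \ref{filling} gives a sequence of at most $A(r)$ moves making the path constant. For each path in the sequence choose a word with value $1$. Consecutive words then differ by slides and by one insertion or its inverse, and the last word is the single letter $1$.

Thus $w$ has value $1$ exactly when it can be brought to the letter $1$ by a computably bounded number of operations. There are finitely many possible sequences of operations and intermediate shapes. Each gives a definable set, and we take their union.
\end{proof}

\begin{prop}\label{bounded}
Given a system of level $m$ and an integer $R$, one can compute finitely many systems of level $m-1$ with the following property. One of them has a solution if and only if the given system has a solution in which every unknown in $B_m$ has displacement at most $R$.
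\end{prop}

\begin{proof}
Introduce new unknowns for inverses, which have the same displacement. Choose for every unknown in $B_m$ a shape of length at most $R$ from type $2$ to type $2$. There are finitely many choices. Replace the unknown by a word of that shape, whose letters $p_i$ are given by unknown coordinates.

Write each coefficient as a fixed word from type $2$ to type $2$. Write a cabled braid $y\circ_1z\in P_l$ as a single letter between two fixed words of value $1$, going from type $2$ to type $l$ and back. Every equation and every cabling condition in $B_m$ now says that a word of known shape has value $1$, and Lemma \ref{words} applies. The permutation of the value of a word is determined by the permutations of the coordinates of its letters. So the permutation conditions are definable as well.
\end{proof}

\section{Canonical paths}\label{Spaths}

In this section we join pairs of elements of $G$ by paths in an auxiliary graph with finite stabilizers. We do so in such a way that finitely many given triangles are tripods, apart from a bounded number of bounded defects.

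\subsection{Cylinders}
Fix $\kappa>0$ with $e^{\kappa\delta}\leq5/4$. For a vertex $c$, let $\rho_c(x,y)$ be the infimum of $\sum e^{-\kappa(x_{i-1}|x_i)_c}$ over all finite sequences of vertices from $x$ to $y$, with $\rho_c(x,x)=0$. This is a metric on the vertex set. The usual estimate for visual metrics \cite[Proposition III.H.3.21]{BH} gives
\begin{equation}\label{visual}
\tfrac12e^{-\kappa(x|y)_c}\leq\rho_c(x,y)\leq e^{-\kappa(x|y)_c}\qquad(x\neq y).
\end{equation}

Let $L>2\delta$ be an integer, to be fixed in the next lemma, and put $\epsilon=\frac12e^{-\kappa L}$. Let $\mathcal A_c$ be the set of pairs $(a,b)$ joined by a geodesic which contains a tight geodesic of length $2L$ with midpoint $c$. Define
$$f_{ab}(c)=\min\Big\{\epsilon,\ \inf_{(a',b')\in\mathcal A_c}\big(\rho_c(a,a')+\rho_c(b,b')\big)\Big\}.$$
For $0<t\leq\epsilon$, the \emph{cylinder} between $a$ and $b$ is
$$Z_t(a,b)=\{c:f_{ab}(c)<t\}.$$
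It is symmetric in $a$ and $b$, equivariant under $G$, and increasing in $t$.

\begin{lem}\label{cyl}
There are positive integer constants $\lambda$, $L$ and $K$ such that every $Z=Z_t(a,b)$ has the following properties.
\begin{enumerate}
\item Each point of $Z$ is within $\lambda$ of every geodesic from $a$ to $b$, and is at distance at least $L$ from $a$ and from $b$.
\item For every integer $s$, at most $K$ points of $Z$ are at distance $s$ from $a$.
\item If $L\leq s\leq d(a,b)-L$, at least one point of $Z$ is at distance $s$ from $a$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c\in Z$. Choose $(a',b')\in\mathcal A_c$ with $\rho_c(a,a')$ and $\rho_c(b,b')$ less than $\epsilon$, and let $c^-,c^+$ be the ends of the tight geodesic in the definition. By \eqref{visual}, or directly when the points coincide, $(a|a')_c$ and $(b|b')_c$ are at least $L$. So $a$ and $b$ are at distance at least $L$ from $c$. Since $(a'|b')_c=0$ and $L>2\delta$, hyperbolicity gives $(a|b)_c\leq2\delta$.

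Let $\gamma$ be a geodesic from $a$ to $b$, and put $s=d(a,c)$. Up to errors depending only on $\delta$, the concatenation $[a,c]\cup[c,b]$ runs along $\gamma$, and $c^-,c^+$ are its points at distance $L$ from $c$. Thus $c^-$, $c$ and $c^+$ lie near $\gamma(s-L)$, $\gamma(s)$ and $\gamma(s+L)$, where we extend $\gamma$ to be constant beyond its ends. Choose $\lambda$, depending only on $\delta$, so that these three errors are at most $\lambda/2$. This proves (1).

Take $k'$ and $K$ from Theorem \ref{bowditch} with $k=\lambda$, and fix $L>\max\{2\delta,\lambda+k'\}$. Any other point of $Z$ at distance $s$ from $a$ lies in $U_\lambda(c)$, on a tight geodesic from $U_\lambda(c^-)$ to $U_\lambda(c^+)$. This proves (2).

For (3), replace the part of $\gamma$ between $\gamma(s-L)$ and $\gamma(s+L)$ by a tight geodesic. Its midpoint $c$ has $f_{ab}(c)=0$.
\end{proof}

Two cylinders from $a$ need not agree where they run together. The next lemma shows that they nearly agree for an average value of $t$. Put
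$$E_t(a;b,b')=\{c\in Z_t(a,b)\,\triangle\,Z_t(a,b'):d(a,c)\leq(b|b')_a\},$$
where $\triangle$ is the symmetric difference.

\begin{lem}\label{average}
For all $a,b,b'$ we have $\displaystyle\int_0^\epsilon|E_t(a;b,b')|\,dt\leq\frac{2K}{1-e^{-\kappa}}$.
\end{lem}

\begin{proof}
Put $p=(b|b')_a$. A vertex $c$ can belong to $E_t$ only if it lies in $Z_\epsilon(a,b)\cup Z_\epsilon(a,b')$, and only when $t$ is between $f_{ab}(c)$ and $f_{ab'}(c)$. Since $(b|b')_c\geq p-d(a,c)$, we have
$$|f_{ab}(c)-f_{ab'}(c)|\leq\rho_c(b,b')\leq e^{-\kappa(p-d(a,c))}.$$
There are at most $2K$ such vertices for each value of $d(a,c)\leq p$. Now sum the geometric series.
\end{proof}

\subsection{Slices}
Fix $t$, and let $Z=Z_t(a,b)$ with $d(a,b)\geq2L+6$. By Lemma \ref{cyl}(1), any $c,c'\in Z$ satisfy
\begin{equation}\label{line}
d(c,c')\leq|d(a,c)-d(a,c')|+4\lambda,\qquad 0\leq d(a,c)+d(c,b)-d(a,b)\leq2\lambda.
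\end{equation}
Put $\mu=10\lambda$. Write $c'\prec c$ if $d(c,c')>\mu$ and $d(a,c')<d(a,c)$, and define
$$h(c)=|\{c'\in Z:c'\prec c\}|-|\{c'\in Z:c\prec c'\}|.$$
The \emph{slices} of $Z$ are the non-empty level sets of $h$, in increasing order. The \emph{window} of a slice $Y$ is $Z\cap U_\mu(Y)$. We will use the following facts.

\begin{enumerate}
\item[(a)] \emph{Exchanging $a$ and $b$ reverses the order of the slices.} By \eqref{line} it reverses $\prec$, and so changes the sign of $h$.

\item[(b)] \emph{If $d(a,c_2)-d(a,c_1)>\mu$, then $h(c_1)<h(c_2)$.} Indeed $c_1\prec c_2$, every point preceding $c_1$ precedes $c_2$, and every point following $c_2$ follows $c_1$.

\item[(c)] \emph{Slices have diameter at most $2\mu$, consecutive slices are within $3\mu$ of each other, and the first slice is within $L+\mu$ of $a$.} This follows from (b), \eqref{line} and Lemma \ref{cyl}(3). For the middle claim, a gap of $2\mu+2$ in distance from $a$ would leave room for a point with an intermediate value of $h$.

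\item[(d)] \emph{Windows have diameter at least $3$.} Given $c\in Z$, Lemma \ref{cyl}(3) gives a point of $Z$ whose distance from $a$ differs from $d(a,c)$ by at least $3$ and at most $3+2\lambda$. It is within $\mu$ of $c$, by \eqref{line}.

\item[(e)] \emph{If $d(c_1,c_2)\leq2\mu$, then $h(c_1)-h(c_2)$ depends only on $a$ and $Z\cap U_{4\mu}(c_1)$.} By \eqref{line}, a point of $Z$ outside this ball precedes both $c_1$ and $c_2$, or follows both.
\end{enumerate}

\subsection{Triangles}
Fix a finite set $v_0$ of vertices of $X$, containing $o$ and of diameter at least $3$. Fix a constant $D$ which bounds the diameters of all the sets in \eqref{path} below, as we can by (a) and (c). Let $\Omega$ be the graph whose vertices are the finite sets of curves with diameter between $3$ and $D$, with an edge for each proper inclusion. The group $G$ acts on $\Omega$ with finite stabilizers, and inverts no edge. There may be infinitely many orbits.

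For $g,g'\in G$, let $W_1,\dots,W_k$ be the windows of the slices of $Z_t(go,g'o)$, in order. We take $k=0$ if $d(go,g'o)<2L+6$. Put $W_0=gv_0$ and $W_{k+1}=g'v_0$. After omitting repetitions, the sequence
\begin{equation}\label{path}
W_0\subseteq W_0\cup W_1\supseteq W_1\subseteq\cdots\subseteq W_k\cup W_{k+1}\supseteq W_{k+1}
\end{equation}
is a path $\omega_t(g,g')$ in $\Omega$. This path is equivariant, and is reversed by exchanging $g$ and $g'$. By Lemma \ref{cyl}(2), its length is at most a constant times $d(go,g'o)+1$.

A \emph{lasso} is a closed path $\alpha\beta\bar\alpha$, where $\beta$ is closed and $\bar\alpha$ is the reverse of $\alpha$. We call $\beta$ its \emph{head}.

\begin{prop}\label{triangles}
There is a computable function $\Lambda$ with the following property. Given $T$ triples of elements of $G$, there is a value of $t$ such that for each of the triples $(g,g',g'')$, the closed path
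$$\omega_t(g,g')\,\omega_t(g',g'')\,\omega_t(g'',g)$$
is homotopic in $\Omega$, relative to its base point, to a product of at most $\Lambda(T)$ lassos with heads of length at most $\Lambda(T)$.
\end{prop}

\begin{proof}
Apply the triples to $o$, obtaining $T$ triangles in $X$. By Lemma \ref{average} we can choose $t$ so that the sets $E_t$ at their $3T$ corners have altogether at most $6TK/(\epsilon(1-e^{-\kappa}))$ elements.

Consider one triangle, with corners $a,b,b'$, and put $D'=4\mu+2L+6$. Call a slice $Y$ of one of the two sides at $a$ \emph{good at $a$} if $U_{D'}(Y)$ misses $E_t(a;b,b')$, and $d(a,c)\leq(b|b')_a-D'$ for all $c\in Y$. If such a slice exists, both sides have length at least $2L+6$, and the two cylinders coincide on $U_{D'}(Y)$. By (c) and (e), $Y$ is then a slice of both cylinders, with the same window in both.

The slices good at $a$ occur in the same order on the two sides. For two slices whose points differ by more than $\mu$ in distance from $a$, this follows from (b). Otherwise it follows from \eqref{line} and (e).

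On the side from $a$ to $b$, the slices good at $a$ precede those good at $b$, by (b) and the identity
$$(b|b')_a+(a|b')_b=d(a,b).$$
Call the remaining slices \emph{bad}. A bad slice lies within $D'$ of one of the sets $E_t$, or lies a bounded distance from the point of the side at distance $(b|b')_a$ from $a$. By Lemma \ref{cyl}(2), the number of bad slices is at most a constant times $T$.

The two paths leaving each corner thus pass through the same sequence of good windows. Between consecutive ones, and between the corner and the first one, they coincide unless one of them passes through a bad slice. In that case they form a bigon, whose length is at most four plus twice the number of bad slices on it. The parts beyond the last good windows form one central loop, whose length is bounded in the same way. After cancelling the common segments, the triangle is a product of lassos whose heads are these bigons and the central loop.
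\end{proof}

\section{Removing the bound}\label{Sremove}

\subsection{Models}
Call a subgroup of $Q$ \emph{admissible} if it is the image of a finite subgroup of $\widehat B$. A \emph{model} $\mathcal V$ is a directed graph with the following data:
\begin{itemize}
\item an admissible subgroup $A_v\leq Q$ for each vertex $v$;
\item an element $q_e\in Q$ and a subgroup $A_e\leq A_v$ for each edge $e$ from $v$ to $v'$, such that $q_e^{-1}A_eq_e\leq A_{v'}$.
\end{itemize}
Its group $V$ is obtained from the free product of the $A_v$ by adjoining a letter $\tau_e$ for each edge, with relations
$$\tau_e^{-1}a\tau_e=q_e^{-1}aq_e\qquad(a\in A_e).$$
Here $a$ is read in $A_v$, and the right hand side is read in $A_{v'}$. If the model is finite, $V$ is the fundamental group of a finite graph of finite groups, and so is virtually free.

The inclusions $A_v\leq Q$ and the assignments $\tau_e\mapsto q_e$ define a homomorphism $V\rightarrow Q$, which we also call $\chi$. We say a homomorphism is \emph{over $Q$} if it commutes with the maps $\chi$. A \emph{submodel} is a subgraph with the same data.

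\begin{lem}\label{extend}
Let $\mathcal V_1$ be a submodel of $\mathcal V_0$. Every homomorphism $\theta:V_1\rightarrow\widehat B$ over $Q$ extends to a homomorphism $V_0\rightarrow\widehat B$ over $Q$.
\end{lem}

\begin{proof}
Each new vertex group is admissible, so by Lemma \ref{torsion} it lifts isomorphically to $\widehat B$. For a new edge $e$, choose $b\in\widehat B$ with $\chi(b)=q_e$. The two homomorphisms
$$a\mapsto b^{-1}\theta(a)b\qquad\text{and}\qquad a\mapsto\theta(q_e^{-1}aq_e)$$
on $A_e$ agree after applying $\chi$. By Lemma \ref{torsion}, a pure braid $p$ conjugates the first to the second. Put $\theta(\tau_e)=bp$.
\end{proof}

\begin{lem}\label{fold}
Let $\mathcal V_1$ be a finite submodel of a model $\mathcal V$. There is a finite model $\mathcal V_0$ containing $\mathcal V_1$, of size computably bounded in terms of the size of $\mathcal V_1$, and a homomorphism $V\rightarrow V_0$ over $Q$ which fixes the generators of $V_1$.
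\end{lem}

\begin{proof}
Identify two vertices outside $\mathcal V_1$ whenever they carry the same subgroup of $Q$. Then identify two edges outside $\mathcal V_1$ whenever they have the same ends, the same $A_e$ and the same $q_e$. Since $Q$ is finite, the result has bounded size. The identification takes generators to generators and relations to relations.
\end{proof}

\subsection{The model of the graph $\Omega$}\label{SSomega}
Choose a representative of each orbit of vertices of $\Omega$, containing one of the curves $c_l$, with $v_0$ representing its own orbit. Let $A_v\leq G$ be the stabilizer of the representative $v$, identified with its image under $\chi$. In each orbit of edges choose an edge $e$ of the form $v\subsetneq t_ev'$, where $v,v'$ are representatives and $t_e\in G$. Let $A_e$ be its stabilizer and put $q_e=\chi(t_e)$.

These data form a model $\mathcal V$, usually infinite. The inclusions $A_v\leq G$ and the assignments $\tau_e\mapsto t_e$ give a homomorphism
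$$\theta_\Omega:V\rightarrow G$$
over $Q$. All the representatives lie in a bounded ball about $o$. So there is a constant bounding the displacements of all the $t_e$ and of all the elements of the $A_v$.

A \emph{frame} at a vertex of $\Omega$ is an element of $G$ which carries a representative to that vertex. Given an edge $ke$, with $k\in G$, and frames $g,g'$ at its two ends, put
$$[g,ke,g']=(g^{-1}k)\,\tau_e\,(t_e^{-1}k^{-1}g')\in V.$$
The outer factors lie in $A_v$ and $A_{v'}$. By the relations of $V$, the product does not depend on the choice of $k$. To the reversed edge we assign the inverse element, and to a constant path the element $g^{-1}g'$ of the vertex group.

For a general path $\omega$ with frames $g,g'$ at its ends, choose frames at the other vertices and multiply. The result $[g,\omega,g']$ is independent of these choices. It is unchanged by translating all three entries, and by homotopy of $\omega$ relative to its ends. It is multiplicative under concatenation, it has one letter $\tau_e^{\pm1}$ for each edge of $\omega$, and
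$$\theta_\Omega([g,\omega,g'])=g^{-1}g'.$$
In particular a lasso gives a conjugate $uru^{-1}$, where $\theta_\Omega(r)=1$ and $r$ has as many letters $\tau_e^{\pm1}$ as the head has edges.

\subsection{Patterns}
Let $\mathcal E$ be a system of level $m$. Call an unknown $x\in B_m$ \emph{pinned} if it is subject to a condition $x=b$ with $b$ a coefficient, or to a cabling condition $x=y\circ_1z$. In any solution, the displacement of a pinned unknown is at most a number computable from $\mathcal E$. This is clear in the first case, and in the second case $x$ fixes some $c_l$.

By adding unknowns, we may assume that all the other equations in $B_m$ have the form $xyz=1$. We call these the \emph{triangular} equations, and let $T\geq1$ be their number. By splitting into finitely many cases, we may assume that every unknown $x\in B_m$ has a prescribed permutation $\pi_x$. Put $\Lambda=\Lambda(T)$.

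A \emph{pattern} consists of:
\begin{itemize}
\item a finite model $\mathcal V_0$ and a submodel $\mathcal V_1$;
\item elements $r_{ij}\in V_1$, for $1\leq i\leq T$ and $1\leq j\leq\Lambda$;
\item an element $s_x\in V_1$ for each pinned unknown $x$;
\item an element $q_x\in Q$ for each unknown $x\in B_m$.
\end{itemize}
It determines two systems, which have no unknowns in common.

\emph{System (I)} is over the virtually free group $V_0$. It has an unknown $\hat x$ for each unknown $x\in B_m$ of $\mathcal E$, and further unknowns $u_{ij}$. We require $\chi(\hat x)=q_x$ for all $x$, and $\hat x=s_x$ when $x$ is pinned. If the $i$-th triangular equation is $xyz=1$, we also require
\begin{equation}\label{sysI}
\hat x\,\hat y\,\hat z=\prod_{j=1}^\Lambda u_{ij}\,r_{ij}\,u_{ij}^{-1}.
\end{equation}

\emph{System (II)} keeps the pinned unknowns of $\mathcal E$ and the unknowns with fewer than $m$ strands, with all their conditions except the triangular equations. It also has an unknown homomorphism $\theta:V_1\rightarrow\widehat B$ over $Q$, and an unknown central element $w_x\in\widehat B$ for each unknown $x\in B_m$ of $\mathcal E$. We require
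\begin{gather*}
\theta(r_{ij})=1\ \text{ for all }i,j,\qquad q_x\chi(w_x)=(\pi_x,0)\ \text{ for all }x,\\
w_xw_yw_z=1\ \text{ for each triangular equation},\qquad x=\theta(s_x)w_x\ \text{ for pinned }x.
\end{gather*}

System (II) can be written as a system of level $m$. The homomorphism is a finite list of unknowns satisfying the relations of $V_1$, and being central means commuting with the $\sigma_i$. Every unknown in $\widehat B$ has a prescribed image under $\chi$, so it equals $b\zeta^i$ with $b\in B_m$ of known permutation and with $0\leq i<\nu$ known. After collecting the powers of $\zeta$, each equation is either impossible or an equation over $B_m$.

We do not ask that $\theta$ take values in $G$. That would be a condition on exponent sums, which our systems do not allow.

\begin{lem}\label{sound}
If (I) and (II) both have solutions for some pattern, then $\mathcal E$ has a solution.
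\end{lem}

\begin{proof}
Extend $\theta$ over $V_0$ by Lemma \ref{extend}, and put $x=\theta(\hat x)w_x$ for every unknown $x$ assigned to $B_m$. Then $\chi(x)=(\pi_x,0)$, so $x$ is a braid with the right permutation. For pinned $x$ this is the value it already has in (II). Since $\theta$ kills the $r_{ij}$, equation \eqref{sysI} gives
$$xyz=\theta(\hat x\hat y\hat z)\,w_xw_yw_z=1.$$
All the other conditions of $\mathcal E$ are part of (II).
\end{proof}

\begin{lem}\label{complete}
From $\mathcal E$ one can compute a finite list of patterns and an integer $R$ with the following property. If $\mathcal E$ has a solution, then for some pattern in the list, (I) has a solution, and (II) has a solution in which every unknown in $B_m$ has displacement at most $R$.
\end{lem}

\begin{proof}
Take a solution, and write each $x\in B_m$ as $g_xw_x$ with $g_x\in G$ and $w_x\in\langle\zeta\rangle$. A triangular equation $xyz=1$ gives $g_xg_yg_z=1$ and $w_xw_yw_z=1$. Choose $t$ by applying Proposition \ref{triangles} to the $T$ triples $(1,g_x,g_xg_y)$. In the group $V$ of Subsection \ref{SSomega}, put
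$$\hat x=[1,\omega_t(1,g_x),g_x].$$
Then $\theta_\Omega(\hat x)=g_x$. By equivariance,
$$\hat x\hat y\hat z=[\,1,\ \omega_t(1,g_x)\,\omega_t(g_x,g_xg_y)\,\omega_t(g_xg_y,1),\ 1\,].$$
Proposition \ref{triangles} therefore gives the equations \eqref{sysI} in $V$. Each $r_{ij}$ has at most $\Lambda$ letters $\tau_e^{\pm1}$ and satisfies $\theta_\Omega(r_{ij})=1$. We pad the products with trivial factors when necessary.

For pinned $x$, put $s_x=\hat x$. Its length is computably bounded, because the displacement of $x$ is. Let $\mathcal V_1$ be the smallest submodel containing the generators which occur in the words $r_{ij}$ and $s_x$. Let $\mathcal V_0$ be given by Lemma \ref{fold}, and put $q_x=\chi(g_x)$. The size of $\mathcal V_0$ and the lengths of these words are computably bounded. So, up to renaming, this pattern belongs to a finite list which we can compute from $\mathcal E$.

The images of the $\hat x$ and the $u_{ij}$ in $V_0$ solve (I). To solve (II), take $\theta$ to be $\theta_\Omega$ on the generators of $V_1$, and use the $w_x$ and the given values of the remaining unknowns. The images of the generators have displacement at most a constant, and the $w_x$ have displacement $0$. The pinned unknowns have computably bounded displacement.
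\end{proof}

\begin{proof}[Proof of Theorem \ref{thmred}]
Compute the list of patterns and the integer $R$ of Lemma \ref{complete}. Use Theorem \ref{DGthm} to discard the patterns for which (I) has no solution. For each remaining pattern, apply Proposition \ref{bounded} to (II) and $R$, and output all the resulting systems of level $m-1$.

If $\mathcal E$ has a solution, then so does one of these systems, by Lemma \ref{complete}. Conversely, a solution of one of them gives a solution of (II) for a pattern where (I) is solvable. Lemma \ref{sound} then gives a solution of $\mathcal E$.
\end{proof}

This completes the proof of Theorem \ref{thmmain}. When a solution exists, we can find one by listing tuples of braids and solving the word problem.

\section{Lifting branched coverings}\label{Sapp}

\subsection{The lifting criteria}
Let $p:M\rightarrow N$ be an $n$-sheeted branched covering with branch locus $\Sigma$ and monodromy $\phi:\pi_1(N\setminus\Sigma)\rightarrow S_n$. Call an $n$-braid \emph{standard} if it is obtained by placing side by side braids of the form $(\sigma_1\cdots\sigma_{k-1})^{\pm1}\in B_k$, where $k\geq1$ may vary. There are finitely many standard $n$-braids. Their conjugates are the braids whose closures are called completely split standard unlinks in \cite{Ko}.

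\begin{thm}[Hansen \cite{Ha}; Kolay \cite{Ko}]\label{criteria}
If $\Sigma$ is empty, then $p$ lifts to a braided embedding if and only if there is a homomorphism $\psi:\pi_1(N\setminus\Sigma)\rightarrow B_n$ with $\perm\circ\psi=\phi$. If $p$ is a smooth branched covering, then it lifts to a smooth braided embedding if and only if there is such a $\psi$ which takes a meridian of each component of $\Sigma$ to a conjugate of a standard braid.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thmlift}]
Let $\langle x_1,\dots,x_k\mid R_1,\dots,R_l\rangle$ be the given presentation, with meridians $M_1,\dots,M_c$ written as words in the $x_i$. Choose standard braids $\beta_1,\dots,\beta_c$. Consider the system
$$R_i(x_1,\dots,x_k)=1,\qquad M_j(x_1,\dots,x_k)=y_j\beta_jy_j^{-1},\qquad\perm(x_i)=\phi(x_i)$$
in unknowns $x_i,y_j\in B_n$. By Theorem \ref{criteria}, $p$ lifts exactly when this system has a solution for one of the finitely many choices of the $\beta_j$. Theorem \ref{thmmain} decides this, and a solution is a braid monodromy.
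\end{proof}

\subsection{Positive factorizations}

\begin{proof}[Proof of Corollary \ref{corqp}]
Let $k=\exp(\beta)$. The braid $\beta$ is quasipositive exactly when $k\geq0$ and the equation
$$\beta=x_1\sigma_1x_1^{-1}\cdots x_k\sigma_1x_k^{-1}$$
has a solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corstein}]
By Wendl \cite{Wn}, the contact structure is Stein fillable if and only if the monodromy is a product of right-handed Dehn twists. Let the page be a disc with $n$ holes. Its mapping class group is the product of the pure braid group on $n$ strands with $\mathbb Z^n$. The first projection shrinks the holes to punctures. The $j$-th integer is obtained by filling in all the holes but the $j$-th, which leaves an annulus.

The twists about curves enclosing a given non-empty set $J$ of holes are the pairs $(x\beta_Jx^{-1},\mathbf 1_J)$. Here $\beta_J$ is a fixed pure braid, $x$ is an arbitrary pure braid, and $\mathbf 1_J$ is the indicator vector of $J$. Only finitely many sequences $J_1,\dots,J_k$ have the required sum in $\mathbb Z^n$. Each gives one equation over $B_n$, whose unknowns have trivial permutations.
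\end{proof}

\subsection{Limitations}
We have produced one algorithm for each $n$, and have given no bound on its running time. We have not treated inequations, or mapping class groups of positive genus.

In the piecewise linear category, the criterion of \cite{Ko} allows any braid with unknotted closure in place of $(\sigma_1\cdots\sigma_{k-1})^{\pm1}$. For simple branched coverings this makes no difference, so Theorem \ref{thmlift} also decides whether they have locally flat piecewise linear lifts. For coverings of higher local degree we do not know how to express that criterion by equations.

\end{document}
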